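\documentclass[a4paper, leqno, 12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{\textsc{A class number formula for Selberg zeta functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\adeg}{\widehat{deg}}
\newcommand{\OO}{\mathcal{O}}
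\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\cpd}{\overline{\partial}}
\newcommand{\half}{\tfrac12}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\footnotesize\textsc{Abstract.-} Let $Z(s)$ be the Selberg zeta function attached to forms of weight one on a hyperbolic surface with regular cusps. Its central point $s=1/2$ corresponds to the bottom of the continuous spectrum. We prove an arithmetic Riemann-Roch theorem at this point, with explicit constants. For $\Gamma_1(N)$ it gives a class number formula: the leading coefficient of $Z(s)$ at $1/2$ is an elementary factor times the squares of a regulator and of the order of the group $T_N$ which obstructs the lifting of weight one forms to characteristic zero. We also prove a reciprocity law for the central values with nebentypus, and the bound $\log|T_p|\leq p^2\log p/192+O(p^2)$. The defect in this bound is the sum of two local terms, at $p$ and at infinity.\\

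\textsc{R\'esum\'e.-} Nous d\'emontrons un th\'eor\`eme de Riemann-Roch arithm\'etique en poids un, au seuil du spectre continu. Pour $\Gamma_1(N)$, il exprime le terme dominant en $s=1/2$ de la fonction z\^eta de Selberg au moyen d'un r\'egulateur et de la torsion de la cohomologie coh\'erente. Nous en d\'eduisons une loi de r\'eciprocit\'e pour les valeurs centrales et une majoration de cette torsion.

\normalsize

\tableofcontents

\section{Introduction}

Let $K$ be a number field and $(\XX\to\Spec\OO_K;\sigma_1,\ldots,\sigma_n)$, $n>0$, the minimal resolution of a pointed stable curve of genus $g$ with smooth generic fiber. Put
\[
C=\sigma_1+\ldots+\sigma_n,\qquad \Omega=\omega_{\XX/\OO_K}(C),\qquad \nu=2g-2+n.
\]
The hyperbolic metrics of the punctured complex fibers make $\Omega$ into a hermitian line bundle $\overline\Omega$, singular along $C$. Freixas \cite{F1} proved a Riemann-Roch formula for $\overline\Omega^2$ in which the analytic torsion is replaced by the derivative at $s=1$ of the Selberg zeta function. For modular curves of prime level he deduced that this derivative is a product of symmetric square $L$-values, up to explicit constants and an undetermined algebraic number. One of his motivations was a question of Fried \cite{Fried}: what arithmetic do the special values of such zeta functions contain, and are they regulators?

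This article answers that question at the center of the critical strip. There the algebraic factor can be determined, and it is the order of a finite group of independent interest.

The point $s=1/2$ belongs to forms of weight one, that is, to square roots of $\Omega$. More generally, let $\LL$ be a line bundle on $\XX$ with an isomorphism
\[
\LL^{\otimes 2e}\simeq\Omega^{\otimes e}(eV),
\]
where $e\geq1$ and $V$ is a vertical $\QQ$-divisor disjoint from $C$. We assume that $\LL$ is \textit{balanced}: $h^0(\LL_K(-C))=h^1(\LL_K)$. For $e=1$ this is automatic. At every complex place $\LL$ determines a twisted Selberg zeta function $Z(s)$. Its leading Taylor coefficient $Z^*$ at $s=1/2$ defines a Quillen metric on the determinant of cohomology $\lambda(\LL)$ (Definition \ref{def:Quillen}). Let $\psi_W$ be $\otimes_j\sigma_j^*\omega_{\XX/\OO_K}$ with the Wolpert metric, and $\Delta$ the divisor on $\Spec\OO_K$ counting the nodes of the fibers. Degrees and intersection numbers are always divided by $[K:\QQ]$.

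\begin{theoremA}
With the normalizations of Section \ref{sec:conv},
\[
12\adeg\lambda(\LL)_Q-\adeg\Delta+\adeg\psi_W
=-\half\,\overline\Omega^2+\tfrac32V^2+\nu\left(12\zeta'(-1)-\half\right).
\]
\end{theoremA}

We apply the theorem to $X_1(N)$ over $\ZZ[1/N]$, $N\geq5$, and to the sheaf $\underline\omega$ of weight one forms. The zeta function is
\[
Z(\Gamma_1(N),s)=\prod_\gamma\prod_{k\geq0}\left(1-\operatorname{sgn}(\operatorname{tr}\gamma)\,e^{-(s+k)\ell(\gamma)}\right),
\]
where $\gamma$ runs over the primitive hyperbolic conjugacy classes of $\Gamma_1(N)\subset\SL_2(\ZZ)$ and $\ell(\gamma)$ is the length of the corresponding geodesic. Three invariants enter the formula.
\begin{itemize}
\item[--] The torsion subgroup $T_N$ of $H^1(X_1(N),\underline\omega)$. A prime $l\nmid N$ divides its order if, and only if, some Katz modular form of weight one and level $N$ over $\mathbb F_l$ does not lift to characteristic zero.
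\item[--] The determinant $\Reg_N$ of the Petersson product $\int f\overline{f'}\,dx\,dy/y$ on a basis of the cusp forms of weight one over $\ZZ[1/N]$. It is $1$ if there are none. Stark's conjecture expresses the Petersson norms of the newforms by logarithms of units \cite{Stark}. We do not use this conjecture.
\item[--] The determinant $\EE_N$ of the form $\sum_j w_j\,a_j(f)\overline{a_j(f')}$ on a basis of the weight one forms over $\ZZ[1/N]$ modulo cusp forms. Here $w_j$ is the width of the $j$-th cusp and $a_j(f)$ the constant term there. It is a positive element of $\ZZ[1/N]$.
\end{itemize}

\begin{theoremB}
For $N\geq5$, the order of $Z(\Gamma_1(N),s)$ at $s=1/2$ is $2\dim S_1(\Gamma_1(N))$, and the leading coefficient is
\[
Z^*=2^{-n}\,e^{-2\nu\zeta'(-1)}\;\EE_N\;|T_N|^2\,\Reg_N^2\;\prod_{p\mid N}p^{a_p},\qquad a_p\in\QQ .
\]
\end{theoremB}

This gives a criterion in the style of Kummer. A prime $l\nmid 2N\EE_N$ divides the algebraic number $e^{2\nu\zeta'(-1)}Z^*/\Reg_N^2$ exactly when there is a non-liftable form of weight one modulo $l$. The exponents $a_p$ can be read from the stable model. For instance, the same method gives
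\begin{equation}\label{eq:Gamma3}
Z(\Gamma(3),\half)=2^{-3}\,3^{43/24}\,e^{-4\zeta'(-1)}.
\end{equation}

The values attached to a single character are algebraic as well. For an odd Dirichlet character $\chi$ modulo $p$, define $Z(\Gamma_0(p),\chi,s)$ by the product over primitive classes of trace $>2$, with the sign replaced by the value of $\chi$ at the lower right entry.

\begin{theoremC}
Let $p\equiv11\bmod12$ be a prime and $\nu=(p+1)/6$. Put
\[
A(\chi)=e^{2\nu\zeta'(-1)}\,Z^*(\Gamma_0(p),\chi)\prod_f\langle f,f\rangle^{-2},
\]
where $f$ runs over the normalized newforms in $S_1(p,\chi)$. There is an integer $k\geq1$ such that $A(\chi)^k\in\QQ(\chi)$ and $\sigma(A(\chi)^k)=A(\sigma\circ\chi)^k$ for every $\sigma\in\operatorname{Gal}(\overline\QQ/\QQ)$.
\end{theoremC}

Schaeffer's computations \cite{Schaeffer} indicate that $T_N$ grows rapidly. By analogy with the conjecture of Bergeron and Venkatesh \cite{BV} one might expect $\log|T_N|$ to be proportional to the volume. In prime level the Riemann-Roch formula has a larger main term. Let $\frac14+r_k^2$ be the eigenvalues of the Maass cusp forms of weight one for $\Gamma_1(p)$, with multiplicity, and put
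\[
\vartheta_\infty=\sum_{0<r_k<1}\log\frac1{r_k},\qquad
\vartheta_p=\frac{\log|H^1(\XX,\LL)[p^\infty]|}{[K:\QQ]},
\]
where $\LL$ is the extension of $\underline\omega$ to a semistable model given by Lemma \ref{lem:extension}.

\begin{theoremD}
For primes $p\geq5$,
\[
\log|T_p|+\vartheta_p+\vartheta_\infty=\frac{p^2\log p}{192}+O(p^2).
\]
In particular, each of the three non-negative terms on the left is at most $p^2\log p/192+O(p^2)$.
\end{theoremD}

We expect $\vartheta_p$ and $\vartheta_\infty$ to be of lower order, in which case $|T_p|$ grows faster than any exponential of the volume. We do not prove this, and we obtain no unconditional lower bound for $|T_p|$.

For compact surfaces, the analogue of Theorem A follows from the theorems of Deligne \cite{Deligne} and Gillet-Soul\'e \cite{GS}, and it underlies the bosonization formulas \cite{ABMNV}. In the presence of cusps, the theorem of \cite{F1} has been extended to even weights by Freixas \cite{F2}, to orbifolds by Freixas and von Pippich \cite{FvP}, to vector bundles twisted by integral powers of $\Omega$ by Finski \cite{Finski}, and to flat unitary bundles by Dutour \cite{Dutour}. In these works the continuous spectrum of $\cpd^*\cpd$ is bounded away from $0$. Stan \cite{Stan} studies the degeneration of spin Selberg zeta functions when the limit has discrete spectrum; see also \cite{AMS}.

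In our case the continuous spectrum is $[0,\infty)$, the cusp forms are embedded at its end point, and the Eisenstein series are not square integrable. We borrow from \cite{F1} the plan of closing the cusps to nodes and smoothing them. The zeta functions of the smoothed surfaces converge for $\Real s>1/2$, and the difficulty is to reach $s=1/2$. We do so by combining a finite dimensional reduction of the Dirac operator with a propagation of smallness. A correction $\det(1-\Theta)$ appears, of a kind known from analytic surgery on cylindrical ends \cite{MM}. It supplies the metric on the Eisenstein series.

The article is organized as follows. Section \ref{sec:conv} fixes the metrics. Section \ref{sec:clutch} constructs the Deligne isomorphism by clutching, and Section \ref{sec:degen} contains the analysis. Theorem A is proved in Section \ref{sec:isometry}, Theorems B and C in Section \ref{sec:values}, and Theorem D in Section \ref{sec:growth}.

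\section{Conventions and notations}\label{sec:conv}

Let $X$ be a compact connected Riemann surface of genus $g$ and $C=p_1+\ldots+p_n$ a reduced divisor, with $\nu=2g-2+n>0$. Write $U=X\setminus C$ and $\Omega=\omega_X(C)$. If $\rho|dz|$ is the complete metric of curvature $-1$ on $U$, we put $\|dz\|=2/\rho$. This is $\sqrt2$ times the norm used in \cite{F1}. At $p_j$ there is a coordinate $q_j$, unique up to rotation, in which the metric is $|dq_j|/(|q_j|\log|q_j|^{-1})$. The Wolpert metric is given by $\|dq_j\|_W=1$.

A \textit{weight one bundle} is a line bundle $L$ with an isomorphism $L^{\otimes2e}\simeq\Omega^{\otimes e}$, from which it inherits a metric. Then $L'=\Omega\otimes L^{-1}$ is also a weight one bundle. Since $\deg L=\nu/2$, the number $n=2d$ is even. A local generator $\alpha$ of $\Omega$ determines local frames $\sqrt\alpha$ of $L$ and $L'$, up to roots of unity. We choose them with product $\alpha$.

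Let $\Gamma\subset\SL_2(\RR)$ be the inverse image of the uniformizing group of $U$. Writing sections as $f(\tau)\sqrt{2\pi i\,d\tau}$ identifies $L$ with the sheaf of weight one forms for a character $\varepsilon$ of $\Gamma$. This character has finite order, is trivial on unipotent elements, and satisfies $\varepsilon(-1)=-1$. We put
\[
Z(s)=\prod_\gamma\prod_{k\geq0}\left(1-\varepsilon(\gamma)e^{-(s+k)\ell(\gamma)}\right),\qquad\Real s>1,
\]
where $\gamma$ runs over the primitive classes of trace $>2$. Up to inversion, $\varepsilon(\gamma)$ is the monodromy of $\sqrt\alpha$ along the closed geodesic, when $\alpha$ takes the value $1$ on its tangent vector. It depends only on the restriction of $L$ to the corresponding annular cover.

Put $M=H^0(L)$ and $S=H^0(L(-C))$, and define $M'$, $S'$ in the same way from $L'$. By duality $H^1(L)=S'^{\vee}$. We assume that $L$ is balanced, and write
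\[
m=\dim S=\dim S'.
\]
The spaces $S$ and $S'$ carry the Petersson norm $\|a\sqrt{dz}\|^2=\frac1{2\pi}\int|a|^2\rho\,dx\,dy$. The values at the cusps in the frames $\sqrt{dq_j/q_j}$ identify $M/S$ and $M'/S'$ with subspaces $E,E'\subset\CC^n$. Both have dimension $d$, by Riemann-Roch. For the standard hermitian form on $\CC^n$, the residue theorem gives
\begin{equation}\label{eq:perp}
\overline{E'}=E^\perp .
\end{equation}
These norms induce a metric $\|\cdot\|_{L^2}$ on $\lambda(L)=\det S\otimes\det S'\otimes\det E$. Theorem \ref{thm:degen} will show that $Z(\half+\mu)=Z^*\mu^{2m}+O(\mu^{2m+1})$, with $Z^*>0$.

\begin{definition}\label{def:Quillen}
The \textit{Quillen metric} on $\lambda(L)$ is
\[
\|\cdot\|_Q=\left(2^n e^{2\nu\zeta'(-1)}Z^*\right)^{-1/2}\|\cdot\|_{L^2}.
\]
\end{definition}

For $n=0$ this is the usual Quillen metric. Indeed, the trace formula gives
\begin{equation}\label{eq:Sarnak}
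\det(\cpd^*\cpd+\mu^2)=\beta(\mu)^\nu\,Z(\half+\mu),
\end{equation}
where $\beta$ is a universal function, holomorphic and without zeros for $\Real\mu>-1$ \cite{Sarnak}, \cite{BS}. The value $\beta(0)=e^{2\zeta'(-1)}$ comes from the identity term, through the formula $\int_0^\infty r^{1-2s}(\coth\pi r-1)\,dr=-\zeta(2s-1)/\cos\pi s$.

\section{Clutching and the Deligne isomorphism}\label{sec:clutch}

\subsection{Preliminaries}
Let $N$ be a line bundle on a family of semistable curves of genus $1+\nu/2\geq2$, with dualizing sheaf $\omega$. Let $\delta$ be the pull-back of the boundary line bundle of the moduli stack. Duality gives $\lambda(N)^{2}\simeq\lambda(\OO)^{2}\otimes\langle N,N\otimes\omega^{-1}\rangle$. Together with the Mumford isomorphism \cite[Sec. 3]{F1}, this yields
\begin{equation}\label{eq:Deligne}
\lambda(N)^{12}\otimes\delta^{-1}\overset\sim\longrightarrow\langle\omega,\omega\rangle\otimes\langle N,N\otimes\omega^{-1}\rangle^{6},
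\end{equation}
compatibly with base change, up to sign. On a smooth complex fiber with smooth metrics, (\ref{eq:Deligne}) is an isometry for the Quillen metric, once the norm on the right is multiplied by
\[
c_\nu=\exp\left(\nu\left(\half-12\zeta'(-1)\right)\right).
\]
This is the theorem of Deligne \cite[Th. 11.4]{Deligne}, with the constant of Gillet-Soul\'e \cite{GS}.

\subsection{Clutching}
Let $(X,C,L)$ be as in Section \ref{sec:conv}, with $n>0$.

\begin{construction}\label{con:clutch}
Number the cusps so that $E$ projects isomorphically onto the first $d$ coordinates. For $u\in\CC$ define
\[
\gl:\CC^n\to\CC^d,\qquad \gl(x)=(x_j-ux_{j+d})_{1\leq j\leq d}.
\]
The determinant of $\gl|_E$ is a polynomial in $u$ which does not vanish at $0$. Fix a root of unity $u$ at which it does not vanish.

For small $t$ let $X_t$ be the curve obtained by plumbing, $q_jq_{j+d}=t$. Identify the frame of $L$ at $p_{j+d}$ with $u$ times the frame at $p_j$. Do the same for $L'$ with $-u^{-1}$ in place of $u$. This gives line bundles $L_t$, $L_t'$ on the whole family, whose product is the dualizing sheaf. After replacing $e$ by a multiple, $L_t^{\otimes2e}\simeq\omega_{X_t}^{\otimes e}$.
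\end{construction}

The sheaf $L_0$ is the kernel of $\gl$ on the direct image of $L$. Hence $H^0(L_0)=S$ and $H^1(L_0)=S'^\vee$, and there is an isomorphism $\lambda(L)\simeq\lambda(L_0)$. Let $\|\cdot\|_P$ be the Petersson metric on $\lambda(L_0)=\det S\otimes\det S'$. Computing determinants in orthonormal bases, we have
\begin{equation}\label{eq:L2P}
\|\cdot\|_{L^2}=\big|\det(\gl|_E)\big|^{-1}\,\|\cdot\|_P .
\end{equation}
The fiber of $\delta^{-1}$ at $X_0$ is $\psi=\otimes_j\omega_{X,p_j}$, and the local equation $t^d$ of the boundary corresponds to $\pm\otimes_j dq_j$ \cite{Knudsen}, \cite[Sec. 6]{F1}. Deligne pairings on $X_0$ can be computed on its normalization. So (\ref{eq:Deligne}) for $L_0$ becomes
\begin{equation}\label{eq:pointed}
\lambda(L)^{12}\otimes\psi\overset\sim\longrightarrow\langle\Omega,\Omega\rangle\otimes\langle L,L\otimes\Omega^{-1}\rangle^6 .
\end{equation}

For a subspace $F\subset\CC^n$ let $P_F$ be the orthogonal projection and $J_F=2P_F-1$. Put $W=\ker\gl$ and $\Theta=J_WJ_E$.

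\begin{lemma}\label{lem:Theta}
We have $|\det(1-\Theta)|=2^d\,|\det(\gl|_E)|^2\neq0$.
\end{lemma}
\begin{proof}
Write $1-\Theta=2J_W(P_W-P_E)$. The last factor maps $E$ to $W^\perp$ by $-P_{W^\perp}$, and $E^\perp$ to $W$ by $P_W$. The two determinants are complementary minors of a unitary matrix, so they have the same modulus. Finally, $\gl/\sqrt2$ is $P_{W^\perp}$ followed by an isometry.
\end{proof}

\section{Degeneration at the central point}\label{sec:degen}

\subsection{Statement of the theorem}
From now on $t=e^{-\Lambda}$, with $\Lambda$ real and large. Near $p_j$ write $q_j=e^{-z}$, $z=x+i\theta$. The \textit{core} $U_0$ is the complement in $U$ of the regions $x>2\pi$. The surface $X_t$ is the union of $U_0$ and of $d$ \textit{necks} $2\pi\leq x\leq\Lambda-2\pi$. Put
\[
\rho_\Lambda^{c}(x)=\frac{\pi/\Lambda}{\sin(\pi x/\Lambda)},\qquad
R=\int_{2\pi}^{\Lambda-2\pi}\rho^{c}_\Lambda\,dx=2\log\Lambda+O(1).
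\]
By Wolpert \cite[Exp. 4.2, Ex. 4.3]{Wolpert}, the hyperbolic metric $\rho_t$ of $X_t$ satisfies
\begin{equation}\label{eq:Wolpert}
\rho_t/\rho=1+O(\Lambda^{-2})\ \text{ on }U_0,\qquad
\rho_t/\rho_\Lambda^{c}=1+O(\Lambda^{-2})\ \text{ on the necks},
\end{equation}
and the pinched geodesics have lengths $\ell_j=2\pi^2/\Lambda+O(\Lambda^{-3})$.

On a neck $\sqrt{dz}$ is a global frame, so $\varepsilon=1$ on the pinched geodesics. With its two orientations, each contributes to the zeta function $Z_t$ of $(X_t,L_t)$ a factor $Z_\ell(s)=\prod_{k\geq0}(1-e^{-(s+k)\ell})^2$. As $\ell\to0$ we have the classical limit (see \cite[Sec. 5]{F1})
\begin{equation}\label{eq:Zl}
\Gamma(s)^2\,\ell^{2s-1}e^{\pi^2/3\ell}Z_\ell(s)\longrightarrow2\pi,
\end{equation}
locally uniformly on $\Real s>0$. Define
\[
\Phi_t(\mu)=Z_t(\half+\mu)\Big/\prod_{j=1}^dZ_{\ell_j}(\half+\mu),\qquad\Real\mu>-\half .
\]
Let $r_1^2\leq r_2^2\leq\ldots$ be the eigenvalues of $\cpd^*\cpd$ on $L_t$, with $r_k\geq0$. By (\ref{eq:Sarnak}), the zeros of $\Phi_t$ are the $\pm ir_k$.

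\begin{theorem}\label{thm:degen}
The function $Z(\half+\mu)$ is holomorphic at $\mu=0$, with a zero of order $2m$ and leading coefficient $Z^*>0$. As $t\to0$,
\[
R^{2m}\,\Phi_t(v/R)\longrightarrow Z^*\,v^{2m}\det(1-e^{-v}\Theta)
\]
uniformly for $|v|\leq1$.
\end{theorem}

\subsection{The half-plane $\Real\mu>0$}
The letter $c$ denotes positive constants, not always the same.

\begin{lemma}\label{lem:propagate}
Let $h_\Lambda$ be holomorphic functions without zeros on a simply connected domain $O$, with $|h_\Lambda|\leq\Lambda^{O(1)}$ on each compact subset. Suppose that $h_\Lambda=h+O(\Lambda^{-c})$ on some disc, where $h$ has no zeros. Then $h$ extends to a holomorphic function without zeros on $O$, and $h_\Lambda=h+O(\Lambda^{-c})$ on each compact subset.
\end{lemma}
\begin{proof}
Choose logarithms of $h_\Lambda$ which converge on the disc. By the Borel-Carath\'eodory inequality they are $O(\log\Lambda)$ on compact subsets. For $\Lambda\leq\Lambda'\leq2\Lambda$, the two constants theorem then gives $\log h_\Lambda-\log h_{\Lambda'}=O(\Lambda^{-c})$ on compact subsets. Sum over dyadic intervals.
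\end{proof}

\begin{proposition}\label{prop:halfplane}
i. On compact subsets of $\Real\mu>-\half$ we have $|\Phi_t|\leq\Lambda^{O(1)}$.

ii. On $\Real\mu>0$ the function $Z(\half+\mu)$ is holomorphic and has no zeros, and $\Phi_t(\mu)=Z(\half+\mu)+O(\Lambda^{-c})$ on compact subsets.
\end{proposition}
\begin{proof}
We first prove the estimate in \textit{ii} for $|\mu-3|\leq1$. The number of primitive closed geodesics of length at most $T$ is $O(e^T)$ on $U$, and also on $X_t$, uniformly in $t$ \cite[Lemma 6.6.4]{Buser}. So those of length at least $\log\Lambda-1$ contribute $O(\Lambda^{-c})$ to the logarithms of the Euler products.

Any other primitive geodesic, unless it is pinched, meets the core and stays in the region $x=O(\Lambda^{1/2})$. This region is incompressible in both surfaces, and on it $\rho_t/\rho=1+O(\Lambda^{-1})$. Hence free homotopy matches these geodesics of $X_t$ and of $U$. It preserves $\varepsilon$, and it preserves lengths up to a factor $1+O(\Lambda^{-1})$. The estimate follows.

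Let $F(\mu)=\det(\cpd^*\cpd+\mu^2)$ on $L_t$. By this estimate, (\ref{eq:Sarnak}) and (\ref{eq:Zl}), we have $\log(F(\mu)/F(3))=O(\log\Lambda)$ for $|\mu-3|\leq1$. Consider the Hadamard product
\[
F(\mu)/F(3)=e^{b(\mu^2-9)}\prod_k(1+y_k)e^{-y_k},\qquad y_k=\frac{\mu^2-9}{r_k^2+9}.
\]
Cauchy's inequalities at $\mu^2=9$ show that $b$ and $\sum_k(r_k^2+9)^{-2}$ are $O(\log\Lambda)$. Since $\log|(1+y)e^{-y}|\leq|y|^2/2$, we get $|F(\mu)/F(3)|\leq\Lambda^{O(1)}$ on compact sets. With (\ref{eq:Zl}) this proves \textit{i}. Lemma \ref{lem:propagate} now gives \textit{ii}.
\end{proof}

\subsection{Reduction to a finite determinant}

\begin{proposition}\label{prop:finite}
There are $\mu_0>0$ and, for small $t>0$, holomorphic functions $G_t$ on $|\mu|<\mu_0$ such that:

i. $G_t$ has the same zeros as $\Phi_t$, with multiplicities, and $|G_t|\leq\Lambda^{O(1)}$;

ii. for $\Real\mu\geq-1/R$,
\[
G_t(\mu)=\mu^{2m}H(\mu,e^{-\mu R})+O(\Lambda^{-1/2}),
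\]
where $H(\mu,\xi)$ is independent of $t$, holomorphic in $\mu$, polynomial in $\xi$, and $H(0,\xi)=\det(1-\xi\Theta)$.
\end{proposition}
\begin{proof}
Write a section of $L_t\oplus\overline{L_t'}$ locally as $\phi=(a\sqrt{dz},b\sqrt{d\overline z})$, and put $\DD\phi=(-2\partial_zb,\,2\partial_{\overline z}a)$. The Dirac operator $\rho_t^{-1}\DD$ is self-adjoint, with eigenvalues $\pm r_k$. So the zeros of $\Phi_t$ are the characteristic values of the Fredholm family $\DD-i\mu\rho_t$. We eliminate invertible blocks from this family. This preserves characteristic values and their multiplicities (see \cite{SZ}).

\textit{Step 1: boundary data.} Near a cusp expand $a=\sum a_k(x)e^{ik\theta}$ and $b=\sum b_k(x)e^{ik\theta}$. For a metric $\varrho(x)|dz|$, the equation $\DD\phi=i\mu\varrho\phi$ reads
\begin{equation}\label{eq:modes}
\partial_xa_k=ka_k+i\mu\varrho\, b_k,\qquad \partial_xb_k=-kb_k-i\mu\varrho\, a_k .
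\end{equation}
For $w^\pm=a_0\mp ib_0$ this gives $\partial_xw^\pm=\mp\mu\varrho\, w^\pm$. On the $n$ boundary circles of $U_0$, split the trace of $\phi$ into
\[
\phi^+=\big((a_k)_{k<0},(b_k)_{k>0},w^+\big),\qquad
\phi^-=\big((a_k)_{k>0},(b_k)_{k<0},w^-\big).
\]
Traces are measured in $H^{1/2}$. On the necks we use the Sobolev norms of the flat metric $|dz|$.

\textit{Step 2: the necks.} Let $|\mu|\leq1/8$. We claim that on the necks the problem
\[
(\DD-i\mu\rho_t)\phi=f\in L^2,\qquad \phi^+\ \text{given},
\]
has a unique solution in $H^1$, and that for $f=0$ it satisfies $\phi^-=B_t(\mu)\phi^+$ with
\begin{equation}\label{eq:Bt}
B_t(\mu)=B(\mu)\oplus e^{-\mu R}J_W+O(\Lambda^{-1/2}).
\end{equation}
Here $B(\mu)$ acts on the non-zero modes and is the analogous operator for the cusps, where $\varrho=1/x$. It is holomorphic in $\mu$, and $B(0)=0$.

First replace $\rho_t$ by $\rho^{c}_\Lambda\leq1/4$, so that the modes decouple. For $k\neq0$ and $\mu=0$, each of $a_k,b_k$ is prescribed at the end from which it decays. The inverse is therefore bounded uniformly in $\Lambda$, and has norm at most $1$ from $L^2$ to $L^2$. A Neumann series treats $|\mu|\leq1/8$. The same argument applies on the cusps, also with the weight $e^{x/2}$. For $x\leq\Lambda/2$ we have $\rho^{c}_\Lambda-1/x=O(x\Lambda^{-2})$. Hence the solutions on the cusps, cut off before the middle of the neck, solve the problem on the neck up to $O(\Lambda^{-2})$.

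For $k=0$ the functions $w^\pm$ are explicit. If a tilde denotes the components in the coordinate of $p_{j+d}$, Construction \ref{con:clutch} gives $a=u\tilde a$ and $b=-u\tilde b$. Thus $w^-=u\tilde w^+$ and $\tilde w^-=\overline uw^+$. The matrix of this exchange is $J_W$, and crossing the neck contributes $e^{-\mu R}$.

Since $e^{|\mu|R}=O(\Lambda^{1/4})$, the full inverse has norm $O(\Lambda^{5/4})$ on $L^2$. The maps from boundary data to $L^2$ and from $L^2$ to boundary data have norm $O(\Lambda^{3/4})$. By (\ref{eq:Wolpert}), restoring $\rho_t$ is a perturbation of norm $O(\Lambda^{-2})$. The claim follows.

Eliminating the necks leaves the family
\[
\phi\longmapsto\big((\DD-i\mu\rho_t)\phi,\ \phi^--B_t(\mu)\phi^+\big),\qquad\phi\in H^1(U_0).
\]

\textit{Step 3: the core.} Let $\cQ_t(\mu)$ be this operator with the $n$ zero modes of the boundary condition omitted. Define $\cQ_0(\mu)$ in the same way from $\rho$ and $B(\mu)$. Then $\cQ_t=\cQ_0+O(\Lambda^{-1/2})$.

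The boundary condition of $\cQ_0(0)$ says that $a$ and $\overline b$ extend holomorphically over the discs around the $p_j$. So $\cQ_0(0)$ is Fredholm with kernel $M\oplus\overline{M'}$. By Serre duality on $X$, its cokernel is detected by pairing with $S\oplus\overline{S'}$. Choose a basis $f_1,\ldots,f_{2m}$ of the latter space, and smooth sources $g_1,\ldots,g_{2m}$ supported in the interior of $U_0$ and dual to this basis.

Let $\mu$ and $t$ be small and $v\in M\oplus\overline{M'}$. There are a unique $\phi$ whose orthogonal projection to the kernel is $v$, and unique numbers $Q_l$, such that
\[
\cQ_t(\mu)\phi=\Big(\sum_lQ_lg_l,\ 0\Big).
\]
They are linear in $v$, holomorphic in $\mu$, and differ by $O(\Lambda^{-1/2})$ from their values at $t=0$. Define $G_t(\mu)$ as the determinant, in a fixed basis, of
\[
v\longmapsto\big((Q_l)_l,\ \text{zero modes of }\phi^--B_t(\mu)\phi^+\big)\in\CC^{2m}\oplus\CC^n .
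\]
Assertion \textit{i} holds by construction.

\textit{Step 4: the leading term.} For $t=0$, the section $\phi$ extends to $U$ as a solution of $(\DD-i\mu\rho)\phi=\sum Q_lg_l$, of polynomial growth in $x$. The $f_l$ are killed by $\DD$ and decay exponentially. Integration by parts gives
\[
Q_l=-i\mu\int_U\langle\phi,f_l\rangle\,\rho\,dx\,dy .
\]
So the first $2m$ rows are divisible by $\mu$, and at $\mu=0$ the quotients are linearly independent on $S\oplus\overline{S'}$. Let $H(\mu,\xi)$ be the determinant formed by these quotients and by the rows $w^--\xi J_Ww^+$. The estimate in \textit{ii} follows from (\ref{eq:Bt}), because $e^{-\mu R}$ is bounded there.

At $\mu=0$ we have $\phi=v$. By (\ref{eq:perp}), $a_0$ ranges over $E$ and $b_0$ over $E^\perp$. Thus $w^-$ induces an isomorphism $(M\oplus\overline{M'})/(S\oplus\overline{S'})\simeq\CC^n$, and $w^+=J_Ew^-$. Therefore $H(0,\xi)$ is a non-zero constant times $\det(1-\xi\Theta)$. We divide $G_t$ and $H$ by this constant.
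\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degen}]
Shrink $\mu_0$ so that $H(\mu,0)$ has no zeros. The quotient $h_t=\Phi_t/G_t$ is holomorphic and has no zeros for $|\mu|<\mu_0$. On a small disc in $\Real\mu>0$, Propositions \ref{prop:halfplane} and \ref{prop:finite} give
\[
h_t=h+O(\Lambda^{-c}),\qquad h(\mu)=\frac{Z(\half+\mu)}{\mu^{2m}H(\mu,0)} .
\]
The subharmonic function $\log|G_t|$ is at most $O(\log\Lambda)$, and is bounded below on that disc. So its $L^1$ norm on compact sets is $O(\log\Lambda)$. By Proposition \ref{prop:halfplane} \textit{i} and the mean value property of $\log|h_t|$, we get $|h_t|\leq\Lambda^{O(1)}$ on compact sets.

By Lemma \ref{lem:propagate}, $h$ extends without zeros to $|\mu|<\mu_0$, and $h_t\to h$ near $0$. Thus $Z(\half+\mu)$ has order $2m$ at $0$, and $Z^*=h(0)$. It is positive because $Z$ is real and has no zeros on $s>1/2$, and tends to $1$ at infinity. Finally, put $\mu=v/R$ in $\Phi_t=h_tG_t$, and use $R^{2m}\Lambda^{-1/2}\to0$.
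\end{proof}

\subsection{Consequence for the Quillen metric}

\begin{corollary}\label{cor:Quillen}
Let $\varsigma(t)$ be a holomorphic frame of $\lambda(L_t)$ near $t=0$, and view $\varsigma(0)$ in $\lambda(L)$. Then
\[
\lim_{t\to0^+}t^{d/12}\,\|\varsigma(t)\|_Q=\|\varsigma(0)\|_Q .
\]
\end{corollary}
\begin{proof}
By Theorem \ref{thm:degen}, Lemma \ref{lem:Theta} and Hurwitz's theorem, $r_1,\ldots,r_m$ are $o(1/R)$ and $r_{m+1}\geq c/R$. Moreover, the value at $0$ of $\Phi_t(\mu)/\prod_{k\leq m}(\mu^2+r_k^2)$ tends to $Z^*\det(1-\Theta)$. Let $\det^>$ be the regularized product of the $r_k^2$ with $k>m$. By (\ref{eq:Zl}) we have $Z_{\ell_j}(\half)\sim2t^{1/6}$. So (\ref{eq:Sarnak}) and Lemma \ref{lem:Theta} give
\begin{equation}\label{eq:large}
t^{-d/6}\det{}^>\longrightarrow2^ne^{2\nu\zeta'(-1)}Z^*\,\big|\det(\gl|_E)\big|^2 .
\end{equation}
The Quillen metric on $\lambda(L_t)$ is $(\det^>)^{-1/2}$ times the $L^2$ metric on the determinant of the subcomplex of the Dolbeault complex with eigenvalues $r_1^2,\ldots,r_m^2$. In view of (\ref{eq:L2P}) and (\ref{eq:large}), it remains to show that this last metric tends to $\|\cdot\|_P$. One frame suffices.

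Choose a reduced divisor $P=P_1+\ldots+P_m$ in the interior of $U_0$ on which no non-zero element of $S$ or $S'$ vanishes. Then $H^1(L_t(P))=0$ for small $t$, and the $H^0(L_t(P))$ form a bundle of rank $m$ with fiber $S$ at $0$. Take a holomorphic frame $s_k(t)$, orthonormal at $t=0$. Let $\eta_l$ be a local section with a simple pole at $P_l$, multiplied by a cut-off function, and let $\alpha_l=\cpd\eta_l$ away from $P_l$. Write
\[
s_k(t)=\tilde s_k+\sum_lb_{kl}(t)\eta_l,
\]
with $\tilde s_k$ smooth. Then $b_{kl}(t)=O(t)$ and $\cpd\tilde s_k=-\sum_lb_{kl}\alpha_l$. The $\tilde s_k$ and $\alpha_l$ span a subcomplex, isomorphic to $H^0(L_t(P))\to L_t(P)|_P$, which computes the cohomology of $L_t$. Hence $\varsigma=\wedge_k\tilde s_k\otimes(\wedge_l\alpha_l)^{-1}$ is a frame.

On a neck, $s_k$ is $\sqrt{dz}$ times a holomorphic function of $(q_j,q_{j+d})$ vanishing at the origin. It is therefore $O(e^{-x}+e^{x-\Lambda})$, and the Gram matrix of the $\tilde s_k$ tends to the identity. Let $\Pi$ be the orthogonal projection onto the small eigenspaces. Then
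\[
\|(1-\Pi)\tilde s_k\|\leq\|\cpd\tilde s_k\|/r_{m+1}=O(tR),
\]
so $\|\wedge_k\Pi\tilde s_k\|\to1$. Construct sections $s_k'$ of $L_t'(P)$ in the same way. The Hodge star identifies the small eigenspace of $L_t$ in degree one, isometrically, with the dual of that of $L_t'$ in degree zero. Consequently
\[
\|\wedge_l\Pi\alpha_l\|\longrightarrow\Big|\det\Big(\frac1{2\pi}\int_Xs_k'(0)\,\alpha_l\Big)\Big| ,
\]
which is the norm of the class of $\wedge_l\alpha_l$ in $\det S'^\vee$. This is the required convergence.
\end{proof}

\section{The metrized Deligne isomorphism}\label{sec:isometry}

\begin{theorem}\label{thm:isometry}
Equip the left side of (\ref{eq:pointed}) with the Quillen and Wolpert metrics, and the right side with $c_\nu$ times the Deligne metric. Then (\ref{eq:pointed}) is an isometry.
\end{theorem}
\begin{proof}
Apply (\ref{eq:Deligne}) to the family $(X_t,L_t)$ and to the frame $\varsigma(t)^{12}\otimes t^d$ of its source. For $t\neq0$ it is an isometry. By Corollary \ref{cor:Quillen}, the norm of the frame tends to that of $\varsigma(0)^{12}\otimes\bigotimes_jdq_j$. A power of the target is isometric to a power of $\langle\omega,\omega\rangle$. By \cite[Sec. 4]{F1}, the metric of this bundle is continuous on the moduli stack of stable curves, and at $X_0$ it is the metric of $\langle\Omega,\Omega\rangle$. Let $t\to0$.
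\end{proof}

\begin{proof}[Proof of Theorem A]
The normalized terms do not change if we extend $K$, resolve the singularities and pull back $\LL$. So we may assume that the root of unity $u$ and the frames of the $\sigma_j^*\LL$ are defined over $K$. The $2e$-th powers of these frames are given by the residue trivializations. Since $V$ is disjoint from $C$, the frames generate $\sigma_j^*\LL$ over $\OO_K$.

Thus we can glue $\sigma_j$ to $\sigma_{j+d}$, and $\LL$ to a line bundle, over $\OO_K$. For the glued curve, $\delta=\OO(\Delta)\otimes\psi^{-1}$ \cite{Knudsen}. Then (\ref{eq:Deligne}) gives
\[
\lambda(\LL)^{12}\otimes\OO(-\Delta)\otimes\psi\overset\sim\longrightarrow\langle\Omega,\Omega\rangle\otimes\langle\LL,\LL\otimes\Omega^{-1}\rangle^6 .
\]
The condition $\det(\gl|_E)\neq0$ is algebraic, so Theorem \ref{thm:isometry} applies at every complex place. Take degrees. Since $\overline\LL=\half(\overline\Omega+V)$, the right side has degree
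\[
\overline\Omega^2+\tfrac32(V+\overline\Omega)(V-\overline\Omega)-\log c_\nu=-\half\overline\Omega^2+\tfrac32V^2-\log c_\nu .\qedhere
\]
\end{proof}

The hypothesis on $V$ can always be met. We need the case $e=1$.

\begin{lemma}\label{lem:extension}
Let $\LL^{\otimes2}\simeq\Omega(V)$, with $V$ any vertical divisor. After extending $K$, we can modify $\LL$ in the fibers which meet $V$ so that $V$ has multiplicity $0$ on the components of the stable model, and $0$ or $1$ on the exceptional curves.
\end{lemma}
\begin{proof}
Choose an extension with even ramification indices at the primes concerned. The multiplicities on the components of the stable model become even. Replace $\LL$ by $\LL(-\lfloor V/2\rfloor)$.
\end{proof}

\section{The central values for modular curves}\label{sec:values}

Let $\Gamma\subset\SL_2(\ZZ)$ be of finite index, containing $-1$ and without elliptic elements. The modular invariant $\jj:X\to\PP^1$ has degree $6\nu$. Put $q=e^{2\pi i\tau}$, so that $\|dq/q\|=4\pi y$. At a cusp of width $w_j$ we have $q_j=q^{1/w_j}$. Let $\overline\MM=\jj^*\OO(1)$ be the bundle of forms of weight $12$, with the norm $|f|(4\pi y)^6$. On the generic fiber, $f\mapsto f\,(dq/q)^6$ is an isometry $\MM\simeq\Omega^{6}$. The theorem of Bost and K\"uhn \cite[Th. 6.1]{Kuhn} states that
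\begin{equation}\label{eq:BK}
\tfrac1{36}\,\overline\MM^2=\nu\,(24\zeta'(-1)-1)=-2\log c_\nu .
\end{equation}
In Theorem A this cancels the constant of Gillet and Soul\'e exactly.

\begin{lemma}\label{lem:Omega}
Let $V_\eta$ be the vertical part of the divisor of $\eta^{24}(dq/q)^6$, as a section of $\Omega^6$ on $\XX$. Then
\[
\overline\Omega^2=-2\log c_\nu+\tfrac16\sum_jw_j\log w_j+\tfrac16\,\Omega\cdot V_\eta .
\]
\end{lemma}
\begin{proof}
Pull back to a regular model on which $\jj$ is a morphism, and write $6\overline\Omega=\overline\MM+A$ with $A$ vertical. As a section of $\MM$, the form $\eta^{24}$ has divisor $\sum w_j\sigma_j+A'$, where $A'$ is contracted by $\jj$. Thus $V_\eta=A+A'$ and $A\cdot A'=6\,\Omega\cdot A'$. It follows that
\[
36\,\overline\Omega^2-\overline\MM^2=A\cdot\MM+6\,A\cdot\Omega=\sum_jw_j\,A\cdot\sigma_j+6\,\Omega\cdot V_\eta .
\]
The generator $\jj\eta^{24}$ of $\sigma_j^*\MM$ maps to $w_j^6(dq_j/q_j)^6$. So $A\cdot\sigma_j=6\log w_j$.
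\end{proof}

\begin{proof}[Proof of Theorem B]
Over $\ZZ[1/N]$ the curve $X_1(N)$ is smooth and its cuspidal divisor is \'etale. The Kodaira-Spencer isomorphism $\underline\omega^{2}\simeq\Omega$ sends the square of Tate's differential to $dq/q$, and the $q_j$ are formal parameters over $\ZZ[1/N,\zeta_N]$ \cite[Ch. 10]{KM}. The constant terms of forms lie in this ring. The Galois group permutes the cusps and commutes with complex conjugation, whence $\EE_N\in\ZZ[1/N]$. The order of vanishing is given by Theorem \ref{thm:degen}.

Over a large field $K$, extend $\underline\omega$ to a bundle $\LL$ as in Lemma \ref{lem:extension}. We compute modulo $\sum_{p\mid N}\QQ\log p$. The divisors $\Delta$, $V$ and $V_\eta$ lie over $N$, and the widths divide $N$. The element $\otimes_jdq_j$ generates $\psi$ away from $N$, and has norm $1$ at every complex place. Hence Theorem A and Lemma \ref{lem:Omega} reduce to $\adeg\lambda(\LL)_Q\equiv0$.

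By duality, $H^1(X_1(N),\underline\omega)/T_N$ is dual to the module of cusp forms. Definition \ref{def:Quillen} therefore gives
\[
2\adeg\lambda(\LL)_Q\equiv\log\left(2^ne^{2\nu\zeta'(-1)}Z^*\right)-\log\left(\EE_N\,|T_N|^2\Reg_N^2\right).\qedhere
\]
\end{proof}

\begin{proof}[Proof of (\ref{eq:Gamma3})]
The Hesse parameter $h=q^{-1/3}+\ldots$ of $X(3)$ has its cusps at $h=\infty$ and $h^3=27$. In the coordinate $w=(h-3)/(3\zeta_3-3)$ they are $\infty,0,1,1+\zeta_3$, and they remain distinct modulo every prime. So $\XX=\PP^1$, $\LL=\OO(1)$, and $\Delta=V=0$.

We have $\|d(1/w)\|_W=3^{3/2}$, and by symmetry $\adeg\psi_W=-6\log3$. At $\infty$, the leading coefficient of $\eta^{24}(dq/q)^6$ in the parameter $1/w$ is a unit times $3^{6-9/2}$. Thus $\Omega\cdot V_\eta=3\log3$, and $\overline\Omega^2=-2\log c_\nu+\frac52\log3$. Theorem A gives $\adeg\lambda(\LL)_Q=\frac{19}{48}\log3$.

Finally $H^1(\LL)=0$. For the standard basis of $H^0(\LL)$, the six minors of the matrix of constant terms are roots of unity, so the Gram determinant is $6$. Hence $16\,e^{4\zeta'(-1)}Z(\half)=6\cdot3^{19/24}$.
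\end{proof}

For Theorem C we use the isometry one place at a time. The next statement also applies to non-congruence groups.

\begin{proposition}\label{prop:algebraic}
Let $L$ be a balanced weight one bundle for $\Gamma$. Suppose that $X$, $\jj$, $L$, the cusps, the frames at the cusps, the $dq_j$ and $u$ are defined over a number field $K$. Choose $K$-bases of $S$, $S'$, $E$, with Gram determinants $\Reg_\sigma$, $\Reg'_\sigma$, $\EE_\sigma$ at the embedding $\sigma$. There are $k\geq1$ and $x\in K^\times$ such that, for every $\sigma$,
\[
\left(\frac{2^ne^{2\nu\zeta'(-1)}Z^*_\sigma}{\EE_\sigma\Reg_\sigma\Reg'_\sigma}\right)^{k}=|\sigma(x)|^2 .
\]
\end{proposition}
\begin{proof}
By the projection formula, $\langle\Omega,\Omega\rangle^{36}$ is isometric to $\langle\OO(1),\OO(1)\rangle^{6\nu}$, where the last pairing is taken on $\PP^1$. An integral generator has norm $c_\nu^{72}$ at every place, by (\ref{eq:BK}). Up to torsion the right side of (\ref{eq:pointed}) is $\langle\Omega,\Omega\rangle^{-1/2}$. So, for the metric of Theorem \ref{thm:isometry}, a power of it has a $K$-rational generator of norm $1$ at every place. The same holds for $\psi$. Compare the resulting generator of a power of $\lambda(L)$ with the one given by the chosen bases.
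\end{proof}

\begin{proof}[Proof of Theorem C]
The group $\Gamma_0(p)$ has no elliptic elements, and $\chi$ is trivial on its unipotent elements. The bundle $L_\chi$ is an eigensheaf of the direct image of $\underline\omega$ from $X_1(p)$. The newforms $f$ form a basis of $S$. Their complex conjugates form a basis of $S'$, with the same norms. In particular $L_\chi$ is balanced.

By the theory of the Tate curve, we can take for $K$ a cyclotomic field in Proposition \ref{prop:algebraic}. An automorphism $\sigma$ carries $L_\chi$ and its newforms to $L_{\sigma\circ\chi}$ and its newforms. Complex conjugation commutes with $\sigma$, so $|\sigma(x)|^2=\sigma(x\overline x)$ and $\EE_\sigma=\sigma(\EE_{\mathrm{id}})$. Therefore $A(\sigma\circ\chi)^k=\sigma(y)$ for one $y\in K$ and all $\sigma$. Taking $\sigma$ trivial on $\QQ(\chi)$ shows that $y\in\QQ(\chi)$.
\end{proof}

\section{The size of the torsion in prime level}\label{sec:growth}

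Let $X=X_1(p)$, $p\geq5$. Then $\nu=(p^2-1)/12$, and there are $d=(p-1)/2$ cusps of width $1$ and $d$ cusps of width $p$. We take $(\XX,\LL)$ as in the proof of Theorem B. Michel and Venkatesh \cite{MV} prove $\dim S_1(p,\chi)\ll_\epsilon p^{6/7+\epsilon}$ for every $\chi$. It follows that
\begin{equation}\label{eq:m}
(m+p)\log p=O(p^2).
\end{equation}

\begin{proposition}\label{prop:degree}
We have $\adeg\lambda(\LL)_Q=-p^2\log p/192+O(p\log p)$.
\end{proposition}
\begin{proof}
Over $\ZZ[\zeta_p]$, the normalization of the $\jj$-line in $X_1(p)$ is a pointed stable curve. Its fiber at $p$ consists of two Igusa curves, exchanged by the Atkin-Lehner involution $w_p$ and crossing at the supersingular points. One contains the cusps of width $1$, the other those of width $p$, and the $q_j$ are formal parameters along the cusps \cite[V.2]{DR}, \cite[Ch. 10, 13]{KM}.

So $\Omega$ has degree $\nu/2$ on each Igusa curve and degree $0$ on the exceptional curves. The divisor $V_\eta$ has multiplicity $0$ on the first Igusa curve, and the multiplicity of $p^6$ on the second. Lemma \ref{lem:Omega} gives
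\[
\overline\Omega^2=-2\log c_\nu+\left(\frac{p(p-1)}{12}+\frac{p^2-1}{24}\right)\log p .
\]
There are $O(p)$ nodes, each lying over a node of $X_0(p)$ of thickness at most $3$. Hence $\adeg\Delta=O(p\log p)$. The multiplicities of $V$ are $0$ or $1$, so $|V^2|\leq\adeg\Delta$. Finally $\adeg\psi_W=0$. Apply Theorem A.
\end{proof}

\begin{proposition}\label{prop:lattices}
We have $\adeg(\lambda(\LL),\|\cdot\|_{L^2})=-\log|T_p|-\vartheta_p+O(p^2)$.
\end{proposition}
\begin{proof}
Let $\mathcal S=H^0(\LL(-C))$, and let $\mathcal F\subset\OO_K^n$ be the module of constant terms of $H^0(\LL)$. The dual of $H^1(\LL)$ is $H^0(\LL(-C-V))$, which lies between $p\mathcal S$ and $\mathcal S$. By (\ref{eq:m}), it suffices to show that $\adeg\mathcal S$ and $\adeg\mathcal F$ are $O((m+p)\log p)$.

\textit{Upper bounds.} A submodule of the trivial hermitian module has degree at most $0$, so $\adeg\mathcal F\leq0$. The Fourier coefficients $a_k$ at a cusp of width $1$ are integral on $\mathcal S$. The strip $y>1/k$ covers each point of $U$ at most $O(k)$ times, whence $|a_k(f)|\ll\sqrt k\,\|f\|$. A non-zero form vanishes to order at most $\nu$. Filtering $\mathcal S$ by the order of vanishing gives $\adeg\mathcal S\leq O(m\log p)$.

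\textit{Lower bounds.} Suppose that $f$ and $f|w_p$ have integral $q$-expansions. Then $f^2\,dq/q$ is a section of $\Omega$ on the stable model, hence on $\XX$. Since $V\geq0$, the form $f$ is a section of $\LL$.

Let $f$ be a normalized newform, or the Eisenstein series with constant term $L(0,\chi)/2$. Then $2pf$ has an integral expansion. Moreover $f|w_p$ is the conjugate form multiplied by a root of unity and by a Gauss sum divided by $\sqrt p$. So $2p^2f\in H^0(\LL)$. The coefficients $a_k(f)$, $k\geq1$, are bounded by the divisor function \cite{DS}. Hence the Petersson norms of the newforms, and the constant terms of the Eisenstein series, are at most $p^{O(1)}$ at every place. These forms generate submodules of finite index of $\mathcal S$ and $\mathcal F$. Hadamard's inequality gives the lower bounds.
\end{proof}

\begin{proposition}\label{prop:spectral}
We have $\log Z^*=-2\vartheta_\infty+O(p^2)$.
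\end{proposition}
\begin{proof}
For $\mu>1/2$, apply the trace formula in weight one \cite[Ch. 9]{Hejhal} to
\[
h_\mu(r)=\log\frac{r^2+4}{r^2+\mu^2}-\frac{4-\mu^2}{r^2+4}.
\]
If $\varphi$ is the scattering determinant, it reads
\begin{multline*}
\sum_kh_\mu(r_k)-\frac1{4\pi}\int_\RR h_\mu(r)\frac{\varphi'}{\varphi}(\half+ir)\,dr\\
=\log\frac{Z(5/2)}{Z(\half+\mu)}-\frac{4-\mu^2}4\,\frac{Z'}Z(5/2)+\nu I_1(\mu)+nI_2(\mu)+\kappa\,h_\mu(0).
\end{multline*}
The $r_k$ are real, and $m$ of them are $0$. The constant $\kappa$ is $O(n)$. The identity and parabolic terms $I_1$, $I_2$ do not depend on the group. All terms continue analytically to $\mu>0$, and $I_1$, $I_2$ have expansions $c_0+c_1\log\mu+o(1)$ at $0$.

Comparison with the Euler product of $\SL_2(\ZZ)$ shows that the terms at $5/2$ are $O(p^2)$. Up to a constant and a factor $p^{as}$ with $a=O(p)$, the function $\varphi(s)$ is the product over odd $\chi$ of the squared ratios of the completed Dirichlet $L$-functions at $2-2s$ and at $2s$ \cite{Young}. The classical zero free region, together with the bound $L(1,\chi)\gg p^{-1/2}$ for the real character, gives
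\[
\frac{\varphi'}{\varphi}(\half+ir)\ll p\,\log^{O(1)}\big(p(2+|r|)\big).
\]
So the integral is $O(p^2)$ for $0\leq\mu\leq1$.

The function $h_1$ is positive and comparable to $(1+r^2)^{-2}$. Taking $\mu=1$ therefore gives $\sum_k(1+r_k^2)^{-2}=O(p^2)$. Now let $\mu\to0$ and compare the terms independent of $\log\mu$. We find
\[
\log Z^*=-\sum_{r_k>0}h_0(r_k)+O(p^2).
\]
To conclude, observe that $h_0(r)=2\log^+(1/r)+O((1+r^2)^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem D]
By Definition \ref{def:Quillen},
\[
\adeg\lambda(\LL)_Q=\adeg(\lambda(\LL),\|\cdot\|_{L^2})+\half\log Z^*+O(p^2).
\]
Insert Propositions \ref{prop:degree}, \ref{prop:lattices} and \ref{prop:spectral}.
\end{proof}

\end{document}
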